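\documentclass[10pt]{amsart}

\usepackage{amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{claim}{Claim}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\dom}{dom}
\newcommand{\Nat}{\mathbb N}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\G}{\mathcal G}
\newcommand{\N}{\mathcal N}
\newcommand{\w}{\omega}
\newcommand{\ck}{\omega_1^{\mathrm{ck}}}
\newcommand{\jump}[1]{\emptyset^{(#1)}}
\newcommand{\rest}{{\upharpoonright}}
\newcommand{\conc}{{}^\frown}
\newcommand{\leT}{\leqslant_{\mathrm T}}
\newcommand{\nleT}{\nleqslant_{\mathrm T}}
\newcommand{\ext}{\sqsubseteq}
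\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\preceq}{\preccurlyeq}

\begin{document}

\title{The non-arithmetic degrees are a degree spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a countable structure whose degree spectrum consists of the non-arithmetic degrees. More generally, we determine the infinite ordinals $\alpha\le\ck$ for which the degrees lying below no $\jump{\beta}$, $\beta<\alpha$, form a degree spectrum: they are $\w$ and the ordinals $\w^\lambda$ with $\lambda$ a limit. The other ordinals are excluded by an iterated priority argument, organised with true stages.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The \emph{degree spectrum} $\Spec(\A)$ of a countable structure $\A$ is the collection of sets $X\subseteq\Nat$ that compute an isomorphic copy of $\A$. For $1\le\alpha\le\ck$, let
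\[
  \N_\alpha=\bigl\{X \,:\, X\nleT\jump{\beta}\text{ for every }\beta<\alpha\bigr\}.
\]
Which of these collections are degree spectra? Slaman \cite{Slaman} and Wehner \cite{Wehner} showed that $\N_1$, the collection of non-computable sets, is one. Kalimullin \cite{Kalimullin} did the same for $\N_2$, and Greenberg, Montalb\'an and Slaman \cite{GMS} for the non-hyperarithmetic sets $\N_{\ck}$. In the other direction, Andrews, Cai, Kalimullin, Lempp, Miller and Montalb\'an \cite{ACKLMM} showed that $\N_n$ is not a spectrum for any finite $n\ge3$. This work left open the first infinite case: are the \emph{non-arithmetic} degrees, $\N_\w$, a degree spectrum? To our knowledge the question has remained open since.

The usual way to build such large spectra is to apply jump inversion to Wehner's family of finite sets. This gives structures whose spectra are the non-low$_\beta$ degrees \cite{GHKMMS}. The method is suited to the hyperarithmetic sets, since these are exactly the sets that are low$_\beta$ for some computable $\beta$. It does not isolate the arithmetic sets: $\emptyset'$ is not low$_n$ for any finite $n$, while some non-arithmetic sets are low$_\w$.

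In this paper we answer the question positively (Theorem~\ref{thm:arithmetic}). For each $n$ we build a structure that has a copy computable from every $X\nleT\jump{2n+1}$, but none computable from $\jump{n}$. We then settle all infinite levels (Theorem~\ref{thm:classification}): \emph{for $\w\le\alpha\le\ck$, the collection $\N_\alpha$ is a degree spectrum if and only if $\alpha=\w$ or $\alpha=\w^\lambda$ for a limit ordinal $\lambda$}. Thus the answer is positive at $\w$, negative at $\w\cdot2$ and at $\w^2$, and positive again at $\w^\w$. The case $\alpha=\ck$ is quoted from \cite{GMS}. The other ordinals $\w^\lambda$ are within reach of the methods of that paper. What is new is the case $\alpha=\w$ and the negative answer at all remaining limit ordinals.

Our starting point is the work of Day, Greenberg, Harrison-Trainor and Turetsky \cite{DGHT} on Borel Wadge classes. Building on Montalb\'an's \emph{true stages} \cite{Montalban:true}, they let finite strings make coherent guesses about transfinite jumps. This allows them to replace a Borel game by an open one, in which the moves that count are those made under correct guesses. We use their relations for a similar exchange. A strategy that needs the $\gamma$th jump of an oracle is replaced by one that needs only the oracle, and a play of the first strategy is recovered along the true stages. This gives the negative results. The positive construction also acts on finite guesses, but it does not need the true stage relations: it acts on all guesses at once, and erases what was done under the false ones.

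Several ingredients have earlier sources. The diagonalisation in Section~\ref{sec:masks} is a variant of Wehner's. The parity device used for erasing is familiar from Cai, F\"urer and Immerman \cite{CFI}. That a difference between computable structures which is visible with $k$ quantifiers can encode $2k$ arithmetic quantifiers is the phenomenon behind the completeness results of Chen, Gonzalez and Harrison-Trainor \cite{CGH} for back-and-forth relations. Such structures are far from ``friendly'' in the sense of \cite{AK}, and we claim no priority for the phenomenon itself. On the negative side, copying a structure from a generic presentation is the idea of \cite{ACKLMM}. Lemma~\ref{lem:fallback} is the basic step of Ash's method \cite{Ash}, and our game is modelled on Montalb\'an's \cite{Montalban:game}. The infinite chain of strategies is a worker argument in the tradition of Harrington and Knight \cite{Knight:workers}; see also \cite{AndrewsKnight}.

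\section{Preliminaries}

\subsection{An informal description of the two arguments}

Fix a set $D$. Wehner's construction, relativised to $D$, uses an oracle $X\nleT D$ to defeat all $D$-computable lists, but it also consults $D$. To remove $D$, we run the construction separately on each finite guess $s$ about $D$. We record the output bit by choosing one of two computable trees. If the guess is false then the two trees are isomorphic, and the choice leaves no trace. If it is true, then $D$ should be able to recover the choice from any copy computed by a given oracle $C$.

For $D=\jump{2k-1}$, the falsity of a guess is a $\Pi^0_{2k}$ statement. We build the trees in $k$ rounds. Each round absorbs two quantifiers of this statement, but adds only one to the cost of reading a copy. After $n+1$ rounds, the head start of $C=\jump{n}$ has been used up.

An infinite head start cannot be used up in this way, because $2\cdot\beta<\beta+\w$. If a spectrum omits only countably many sets, then $\jump{\beta+\w}$ can compute with the back-and-forth types of rank $\beta$ in the structure. An oracle that handles the types for the next $\gamma$ levels can use true stages to imitate an oracle that is $\gamma$ jumps stronger. We chain infinitely many such imitations, and tie the chain to a copy computed by a generic set.

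\subsection{Computable ordinals}

When working with a computable ordinal $\alpha$, we fix a sufficiently long computable well-ordering $\Lambda$, and write the ordinals below $\w^\Lambda$ in Cantor normal form. Then addition, left subtraction and the set of limit ordinals are computable. We let $Z^{(0)}=Z$ and $Z^{(\beta+1)}=(Z^{(\beta)})'$, and take effective joins at limits. Uniformly in all the data, $Z^{(\gamma)}\leT Z^{(\beta)}$ for $\gamma\le\beta$, and $(Z^{(\beta)})^{(\gamma)}\equiv_{\mathrm T}Z^{(\beta+\gamma)}$.

Languages are computable and, without loss of generality, relational. Equality counts as an atomic formula.

\subsection{True stages}

Let $\gamma$ be a computable ordinal. In \cite[\S2.3 and \S7]{DGHT}, relations $\preceq_\beta$, for $\beta\le\gamma$, are defined on finite and infinite strings. Fix $Z\in2^\w$. For numbers $r\le t$ we write $r\preceq_\beta t$ if $Z\rest r\preceq_\beta Z\rest t$, and we call $t$ \emph{true} if $Z\rest t\preceq_\gamma Z$. We use the following properties, proved there. They hold uniformly in $\gamma$ and $Z$.

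\begin{enumerate}[label=\textup{(TS\arabic*)},leftmargin=4em]
\item\label{ts:nested} The relation $\preceq_0$ is $\le$. If $\beta\le\beta'$ and $r\preceq_{\beta'}t$, then $r\preceq_\beta t$.
\item\label{ts:tree} Each $\preceq_\beta$ is a partial ordering with least element $0$. If $r\le s$ and $r,s\preceq_\beta t$, then $r\preceq_\beta s$.
\item\label{ts:club} If $r\preceq_\beta s\preceq_\beta t$ and $r\preceq_{\beta+1}t$, then $r\preceq_{\beta+1}s$.
\item\label{ts:max} For $r\le t$ there is a greatest $\beta\le\gamma$ with $r\preceq_\beta t$, and $Z$ computes it from $r$ and $t$.
\item\label{ts:true} The true stages form an infinite branch of the tree $(\Nat,\preceq_\gamma)$. The sequence of strings $Z\rest t$, for true $t$, is Turing equivalent to $Z^{(\gamma)}$.
\end{enumerate}

Apply the reduction in \ref{ts:true}, for $t$ steps, to the list of strings $Z\rest r$ with $r\preceq_\gamma t$. This gives a $Z$-computable sequence of finite strings $g_t$, the \emph{guesses}. For true $t$ we have $g_t\prec Z^{(\gamma)}$, and $|g_t|\to\infty$ along the true stages.

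\subsection{Category}

Let $\xi$ be a computable limit ordinal. A subset of $2^\w$ or $2^\w\times2^\w$ is \emph{$\xi$-simple} if it is lightface $\Sigma^0_\eta$ for some $\eta<\xi$. An index for such a set includes $\eta$. We write $\tau\Vdash Q$ if $Q$ is comeagre among the extensions of the string $\tau$. A string \emph{meets} a set of strings $W$ if it has an initial segment in $W$, and \emph{avoids} $W$ if it has no extension in $W$. A real meets or avoids $W$ if one of its initial segments does.

We use the standard facts about Cohen forcing for hyperarithmetic sets; see \cite{Kechris} and \cite[Ch.~IV]{Sacks}. The first two are uniform in all the data.

\begin{enumerate}[label=\textup{(F\arabic*)},leftmargin=4em]
\item\label{f:quant} If $Q\subseteq2^\w\times2^\w$ is $\xi$-simple, then so is $\{G:\sigma\Vdash\{H:(G,H)\in Q\}\}$.
\item\label{f:def} For $\xi$-simple $Q$, the oracle $\jump{\xi}$ decides whether $\tau\Vdash Q$.
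\item\label{f:truth} Suppose that for all $\eta<\xi$, the real $X$ meets or avoids every $\jump{\eta}$-c.e.\ set of strings. Then for $\xi$-simple $Q$, we have $X\in Q$ if and only if $\tau\Vdash Q$ for some $\tau\prec X$.
\end{enumerate}

\subsection{Trees}

The structures we build are rooted trees, with a relation for ``child of'' and a unary predicate for each label $i\in\Nat$. Each node has exactly one label. If $x$ is a node of $M$, then $M_x$ is the subtree with root $x$. We use two operations. In both, the new root has label $0$.

The \emph{product} $\prod_iM_i$ has a root with one child labelled $i$ for each index $i$. The only child of that node is the root of a copy of $M_i$. If $M_x$ is a product, we write $x/i$ for the root of its $i$th factor; it can be found computably from $M$. Products with isomorphic factors are isomorphic.

The \emph{family} $[M_j:j\in J]$ has a root whose children are the roots of infinitely many copies of each $M_j$. Its isomorphism type depends only on the set of isomorphism types of the $M_j$.

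Both operations take uniformly $X$-computable sequences of trees to $X$-computable trees, uniformly.

\section{Masks}\label{sec:masks}

\subsection{From masks to spectra}

\begin{definition}
A \emph{mask} for a set $D$ is a uniformly computable collection of trees $E_{s,i}$, for $s\in2^{<\w}$ and $i<2$, such that $E_{s,0}\cong E_{s,1}$ whenever $s\nprec D$.

The mask is \emph{legible from} $C$ if for every $C$-computable tree $M$ there is a partial $D$-computable function which, given $s\prec D$ and a node $x$ with $M_x\cong E_{s,i}$, returns~$i$.
\end{definition}

\begin{proposition}\label{prop:wehner}
From an index of a mask for $D$ we can effectively obtain trees $T(X)$, uniformly computable from $X\in2^\w$, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The trees $T(X)$, for $X\nleT D$, are all isomorphic.
\item If $C\leT D$, the mask is legible from $C$, and $X\nleT D$, then $T(X)$ has no $C$-computable copy.
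\end{enumerate}
\end{proposition}

\begin{proof}
Let $\varphi_e$ list the Turing functionals with values in $\{0,1\}$. Fix $e$. Let $\ell_0=0$. Given $\ell_m$, let $\ell_{m+1}$ be the least $t>\ell_m$ such that $\varphi_e^{D\rest t}(e,\ell_m)$ converges within $t$ steps, and let $c_m$ be its value. These sequences may be finite. For $Z\in2^\w$ define $F_e(Z)\in2^\w$ by
\[
 F_e(Z)(i)=\begin{cases}
   Z(m)&\text{if $i=\ell_m$ and $Z(j)=c_j$ for all $j<m$,}\\
   0&\text{otherwise.}
 \end{cases}
\]
To decide whether $i$ is some $\ell_m$, and if so to find $c_0,\dots,c_{m-1}$, we need only $D\rest i$. Running this calculation on an arbitrary string $s$ of length $i$ gives a total computable functional $h(e,s,Z)\in\{0,1\}$ with $F_e(Z)(i)=h(e,D\rest i,Z)$.

\begin{claim}
If $Z\nleT D$, then $F_e$ is constant on a neighbourhood of $Z$, and $F_e(Z)$ is not the function $i\mapsto\varphi_e^D(e,i)$.
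\end{claim}

Suppose that there is a last term $\ell_m$. Then $\varphi_e^D(e,\ell_m)$ diverges, and $F_e(Z)$ depends only on $Z\rest(m+1)$. Otherwise $(c_m)$ is an infinite $D$-computable sequence, so there is a least $m$ with $Z(m)\ne c_m$. Again $F_e(Z)$ is determined by $Z\rest(m+1)$, and $F_e(Z)(\ell_m)=Z(m)\ne\varphi_e^D(e,\ell_m)$. This proves the claim.

Now let
\[
  H_e(Z)=\prod_{s\in2^{<\w}}E_{s,h(e,s,Z)},\qquad
  T(X)=\prod_{e}\,\bigl[H_e(\sigma\conc X):\sigma\in2^{<\w}\bigr].
\]
The factors of $H_e(Z)$ with $s\nprec D$ do not depend on $Z$, up to isomorphism. The factor for $s=D\rest i$ is $E_{s,F_e(Z)(i)}$. So the isomorphism type of $H_e(Z)$ depends only on $e$ and $F_e(Z)$.

For (a), let $X\nleT D$. Then
\[
  \{F_e(\sigma\conc X):\sigma\in2^{<\w}\}=\{F_e(Z):Z\nleT D\}.
\]
The left side is contained in the right because $\sigma\conc X\nleT D$. The other inclusion holds because $F_e$ is constant near each $Z\nleT D$. The right side does not mention $X$, and (a) follows.

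For (b), suppose that $M$ is a $C$-computable copy of $T(X)$, with root $o$. Let $x_e$ be the numerically least child of $o/e$. Then $M_{x_e}\cong H_e(Z_e)$ for some $Z_e\nleT D$. Applying legibility to $s=D\rest i$ and the node $x_e/s$, we see that $(e,i)\mapsto F_e(Z_e)(i)$ is $D$-computable. An index $e$ for this function contradicts the claim.
\end{proof}

\subsection{Erasing true sentences}

A \emph{sentence of rank $0$} is one of the truth values $\top$ and $\bot$. A \emph{sentence of rank $\rho>0$} is an expression
\[
   P=\bigwedge_{a\in\Nat}\ \bigvee_{b\in\Nat}Q_{a,b},
\]
where $(Q_{a,b})$ is a computable array of sentences of ranks below $\rho$. Sentences are given by indices, which include their ranks. The truth of a sentence of finite rank $k$ is $\Pi^0_{2k}$. Conversely, for $k\ge1$, a $\Pi^0_{2k}$ statement can be effectively written as a sentence of rank $k$. By effective transfinite recursion, a finite Boolean combination of statements $m\in\jump{\zeta}$ can be effectively written as a sentence of rank below $\zeta+\w$.

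We define computable trees $Y_0(P)$ and $Y_1(P)$ by effective transfinite recursion. Both $Y_0(\top)$ and $Y_1(\top)$ are a single node labelled $0$. The tree $Y_i(\bot)$ is a single node labelled $i$. For $P$ as displayed above and finite $F\subset\Nat$, with characteristic function $\chi_F$, let
\[
   K_{a,F}=\prod_bY_{\chi_F(b)}(Q_{a,b}),
\]
and let
\[
   Y_0(P)=\prod_a\,\bigl[K_{a,F}:|F|\text{ odd}\bigr],\qquad
   Y_1(P)=\prod_a\,\bigl[K_{a,F}:|F|\text{ even}\bigr].
\]

Given a tree $M$, we also define a test $R(P,x)$ on its nodes. If $P$ has rank $0$, then $R(P,x)$ says that $x$ has label $0$. Otherwise $R(P,x)$ says that for every $a$, at least one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item $Q_{a,b}$ is true for some $b$;
\item for every child $z$ of $x/a$ there is some $b$ such that $R(Q_{a,b},z/b)$ fails.
\end{enumerate}
We read the references to $x/a$ and $z/b$ as quantifiers over nodes, universal and existential respectively, so that the test makes sense at every node.

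\begin{lemma}\label{lem:erase}
If $P$ is true, then $Y_0(P)\cong Y_1(P)$. If $P$ is false and $M_x\cong Y_i(P)$, then $R(P,x)$ holds if and only if $i=0$.
\end{lemma}

\begin{proof}
We use induction on the rank. Rank $0$ is clear.

Suppose that $P$ is true. For each $a$ choose $b$ with $Q_{a,b}$ true. By induction, $K_{a,F}\cong K_{a,F\triangle\{b\}}$ for every $F$. So the same isomorphism types occur in the odd and even families, and $Y_0(P)\cong Y_1(P)$.

Suppose that $P$ is false. Then (i) fails for some $a$; consider any such $a$. Each child $z$ of $x/a$ is the root of a copy of some $K_{a,F}$. Since all the $Q_{a,b}$ are false, by induction $R(Q_{a,b},z/b)$ fails exactly when $b\in F$. So (ii) says that no child corresponds to $F=\emptyset$. This is true of the odd family and false of the even one.
\end{proof}

\begin{lemma}\label{lem:cost}
Suppose that $M$ is $C$-computable.
\begin{enumerate}[label=\textup{(\alph*)}]
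\item If $C=\jump{n}$, then for $P$ of rank at most $k$, the relation $R(P,x)$ is $\Pi^0_{d}$ uniformly in $P$, where $d=\max\{2k,n+k+1\}$.
\item For $P$ of rank $\rho$, the oracle $C^{(\rho+\w)}$ decides $R(P,x)$, uniformly in $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) we use induction on $k$. The atomic relations of $M$ are $\Delta^0_{n+1}$, which gives the case $k=0$. Let $d$ be the bound for $k$, and let $P$ have positive rank at most $k+1$. Condition (i) is $\Sigma^0_{2k+1}$. Since $d\ge n+1$, condition (ii) is $\Pi^0_{d+1}$. So $R(P,x)$ is $\Pi^0_{d'}$, where $d'=\max\{2k+2,d+1\}=\max\{2k+2,n+k+2\}$.

For (b), both the truth of $P$ and $R(P,x)$ are $\Pi^0_2$ in $M$ together with the same information for smaller ranks. By effective transfinite recursion they are decided by $C^{(2\cdot\rho+2)}$, and $2\cdot\rho+2<\rho+\w$.
\end{proof}

\begin{proposition}\label{prop:masks}
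Uniformly in $n$ and $\mu$, there are:
\begin{enumerate}[label=\textup{(\alph*)}]
\item a mask for $\jump{2n+1}$ that is legible from $\jump{n}$;
\item a mask for $\jump{\w^{\mu+1}}$ that is legible from $\jump{\w^\mu}$.
\end{enumerate}
\end{proposition}

\begin{proof}
In either case let $D$ be the first set and $C$ the second. Let $P_s$ be a sentence expressing $s\nprec D$. Let $E_{s,i}$ be the product whose factors $0$ and $1$ are $Y_i(P_s)$ and $Y_{1-i}(P_s)$. By Lemma~\ref{lem:erase}, this is a mask for $D$. By the same lemma, if $s\prec D$ and $M_x\cong E_{s,i}$, then $R(P_s,x/j)$ fails exactly for $j=1-i$. So the mask is legible from $C$ provided that, for $C$-computable $M$, the failure of $R(P_s,y)$ is $D$-c.e., uniformly in $s$ and $y$.

In case (a), $s\nprec D$ is $\Delta^0_{2n+2}$, so we can take $P_s$ of rank $n+1$. By Lemma~\ref{lem:cost}(a), the failure of $R(P_s,y)$ is $\Sigma^0_{2n+2}$, that is, c.e.\ in $D$.

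In case (b), $s\nprec D$ concerns finitely many columns of $D$. So we can take $P_s$ of rank $\rho_s<\w^{\mu+1}$. Then $\w^\mu+\rho_s+\w\le\w^{\mu+1}$, and by Lemma~\ref{lem:cost}(b), $D$ decides $R(P_s,y)$.
\end{proof}

\section{Classification of the collections \texorpdfstring{$\N_\alpha$}{N-alpha}}

We can now answer the question from the introduction.

\begin{theorem}\label{thm:arithmetic}
There is a countable structure $\A$ such that a set $X$ computes a copy of $\A$ if and only if $X$ is not arithmetic.
\end{theorem}

\begin{proof}
Let $T_n(X)$ be the trees that Proposition~\ref{prop:wehner} gives for the mask of Proposition~\ref{prop:masks}(a). The product $\prod_nT_n(X)$ is computable from $X$. By Proposition~\ref{prop:wehner}(a), its isomorphism type is the same for all non-arithmetic $X$; let $\A$ be a tree of this type.

If a set $X\leT\jump{n}$ computed a copy of $\A$, then the $n$th factor of $\A$ would have a $\jump{n}$-computable copy. This contradicts Proposition~\ref{prop:wehner}(b).
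\end{proof}

\begin{remark}
By \cite{Knight:jumps}, the degrees of the copies of $\A$ are exactly the non-arithmetic degrees, and by \cite{HKSS} there is a graph with the same property. Some gap between the two oracles in Proposition~\ref{prop:masks}(a) is necessary. A mask for $\jump{n}$ that is legible from $\jump{n}$ would make $\N_{n+1}$ a spectrum, and for $n\ge2$ this is impossible by \cite{ACKLMM}.
\end{remark}

The general result is the following.

\begin{theorem}\label{thm:classification}
Let $\w\le\alpha\le\ck$. Then $\N_\alpha$ is the degree spectrum of a countable structure if and only if $\alpha=\w$ or $\alpha=\w^\lambda$ for some limit ordinal $\lambda$.
\end{theorem}

The negative cases depend on the existence of an infinite head start, which we formulate as follows.

\begin{definition}\label{def:ladder}
Let $\xi_0<\xi_1<\cdots$ be a computable sequence of ordinals with limit $\alpha$. Define $\gamma_k$ and $\theta_k$ by
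\[
  \xi_k+\gamma_k=\xi_{k+1},\qquad \theta_0=0,\qquad \theta_{k+1}=\theta_k+\gamma_k+1.
\]
The sequence is a \emph{ladder} for $\alpha$ if $\theta_{k+2}+\w\le\xi_k$ for all $k$.
\end{definition}

\begin{lemma}\label{lem:ladder}
Every computable limit ordinal $\alpha$, other than $\w$ and the ordinals $\w^\lambda$ with $\lambda$ a limit, has a ladder.
\end{lemma}

\begin{proof}
Suppose first that $\alpha$ is a power of $\w$. Then $\alpha=\gamma\cdot\w$, where $\gamma\ge\w$ is also a power of $\w$. Let $\xi_k=\gamma\cdot(k+3)$. Then $\gamma_k=\gamma$ and $\theta_{k+2}=\gamma\cdot(k+2)+1$, so $\theta_{k+2}+\w\le\xi_k$.

Otherwise $\alpha=\alpha'+\eta$, where $\eta\le\alpha'$ is an infinite power of $\w$. Let $\xi_k=\alpha'+\eta_k$, with $(\eta_k)$ computable, increasing and cofinal in $\eta$. Each $\gamma_k$ is below $\eta$, and hence so is each $\theta_k$. Thus $\theta_{k+2}+\w\le\eta\le\xi_k$.
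\end{proof}

\begin{theorem}[Copying theorem]\label{thm:copy}
Let $\alpha$ be a computable ordinal that either has a ladder or is an infinite successor. If $\N_\alpha\subseteq\Spec(\A)$, then $\jump{\beta}\in\Spec(\A)$ for some $\beta<\alpha$.
\end{theorem}

The proof occupies the last two sections. We first derive the classification.

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
The case $\alpha=\w$ is Theorem~\ref{thm:arithmetic}. The case $\alpha=\ck=\w^{\ck}$ is the theorem of \cite{GMS} that the non-hyperarithmetic degrees are a spectrum.

Let $\alpha=\w^\lambda$ with $\lambda$ a computable limit ordinal, and let $(\mu_n)$ be computable, increasing and cofinal in $\lambda$. Let $T_n(X)$ come from the mask of Proposition~\ref{prop:masks}(b) for $\mu=\mu_n$. The ordinals $\w^{\mu_n+1}$ are below $\alpha$, so the trees $\prod_nT_n(X)$, for $X\in\N_\alpha$, are all isomorphic. Each set outside $\N_\alpha$ is computable from some $\jump{\w^{\mu_n}}$, and so computes no copy of the $n$th factor. Hence $\N_\alpha$ is a spectrum.

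For every other $\alpha$, Lemma~\ref{lem:ladder} and Theorem~\ref{thm:copy} show that a spectrum which includes $\N_\alpha$ also contains a set outside $\N_\alpha$.
\end{proof}

\section{The copying theorem}

Fix $\alpha$ and $\A$ as in Theorem~\ref{thm:copy}. The complement of $\N_\alpha$ is countable, so $\Spec(\A)$ is comeagre. We assume that $\A$ is infinite. (If it is finite, then its diagram is computable from comeagre many oracles, and so is computable.)

\subsection{Types}

The \emph{variables} are the natural numbers and one further symbol $*$. An \emph{assignment} is a map from a finite set of variables into a structure. It need not be injective.

Let $a$ and $b$ be assignments with the same domain, possibly into different structures. We write $a\equiv_0b$ if they satisfy the same atomic formulas. For $\beta>0$, we write $a\equiv_\beta b$ if for all $\beta'<\beta$, every assignment $a'\supseteq a$ is $\equiv_{\beta'}$ to some $b'\supseteq b$, and conversely. These are equivalence relations, which become finer as $\beta$ increases. They are preserved by restricting the domain and by renaming variables.

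A \emph{$\beta$-type} $p$ is an $\equiv_\beta$-class of assignments into $\A$; their common domain is $\var(p)$. An assignment into any structure \emph{has type} $p$ if it is $\equiv_\beta$ to the members of $p$. A $\beta$-type determines a $\beta'$-type for each $\beta'\le\beta$. If $*\in\var(p)$ and $v\notin\var(p)$, then $p[v]$ is the result of renaming $*$ as $v$; similarly for assignments.

For types $p$ and $q$ of levels at least $\beta$, we write
\[
   p\ext_\beta q
\]
if $\var(p)\subseteq\var(q)$ and $a\equiv_\beta b\rest\var(p)$ for $a\in p$ and $b\in q$. This relation is transitive, and becomes stronger as $\beta$ increases.

\begin{lemma}\label{lem:amalgam}
Let $p$ be a $\kappa$-type, let $w$ be a $\kappa'$-type, and let $\beta<\kappa,\kappa'$. Suppose that the restrictions of $p$ and $w$ to $V=\var(p)\cap\var(w)$ have the same $(\beta+1)$-type. Then there is a $\kappa$-type $p^+$, with variables $\var(p)\cup\var(w)$, such that $p\ext_\kappa p^+$ and $w\ext_\beta p^+$.

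In particular, this holds if $p\ext_{\beta+1}w$.
\end{lemma}

\begin{proof}
Take $a\in p$ and $c\in w$. Since $a\rest V\equiv_{\beta+1}c\rest V$, there is some $a'\supseteq a\rest V$ with $a'\equiv_\beta c$. Let $p^+$ be the $\kappa$-type of $a\cup a'$.
\end{proof}

\subsection{Names for types}

For a Turing functional $\Psi$ and $G\in2^\w$, let $\Psi[G]$ be the structure on $\Nat$ in which a relation of the language holds of a tuple if and only if $\Psi^G$ outputs $1$ on that atomic fact. The sets $\{G:\Psi[G]\cong\A\}$ are analytic, and their union is comeagre. So one of them is comeagre above some string. Building that string into the functional, we obtain $\Phi$ such that $\Phi[H]\cong\A$ for comeagre many $H$.

A \emph{name} for a $\beta$-type $p$ is a pair $(\sigma,b)$, with $b$ an assignment into $\Nat$, such that
\[
   \sigma\Vdash\{H: b\text{ has type $p$ in }\Phi[H]\}.
\]
It is also a name for the types of lower level determined by $p$.

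\begin{lemma}\label{lem:names}
Every $\beta$-type has a name. Uniformly in $\beta$, the oracle $\jump{\beta+\w}$ decides:
\begin{enumerate}[label=\textup{(\alph*)}]
\item whether a given pair is a name for a $\beta$-type;
\item whether $p\ext_\beta q$, given names for $p$ and $q$;
\item whether an atomic formula holds in $p$, given a name for $p$.
\end{enumerate}
Further, the set $\{G: a\text{ has type $p$ in }\Psi[G]\}$ is $(\beta+\w)$-simple, uniformly in $\Psi$, $a$ and a name for the $\beta$-type $p$.
\end{lemma}

\begin{proof}
The Borel sets $\{H:b\text{ has type $p$ in }\Phi[H]\}$, as $b$ varies, cover a comeagre set. So one of them is comeagre above some $\sigma$, which gives a name.

The set of pairs $(G,H)$ with $(\Psi[G],a)\equiv_\beta(\Phi[H],b)$ is $(\beta+\w)$-simple, since each step in the definition of $\equiv_\beta$ adds two quantifiers. By \ref{f:quant}, so is
\[
  Q(\Psi,a,\sigma,b)=\bigl\{G:\sigma\Vdash\{H:(\Psi[G],a)\equiv_\beta(\Phi[H],b)\}\bigr\}.
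\]
If $(\sigma,b)$ names $p$, then this is the set of $G$ such that $a$ has type $p$ in $\Psi[G]$. This proves the last assertion.

A pair $(\sigma,b)$ is a name if and only if $\sigma\Vdash Q(\Phi,b,\sigma,b)$. Indeed, if this holds, choose $G$ in that set with $\Phi[G]\cong\A$; then $(\sigma,b)$ names the type of $b$ in $\Phi[G]$. The converse is immediate. If $(\sigma,b)$ names $p$ and $(\sigma',b')$ names $q$, with $\var(p)\subseteq\var(q)$, then $p\ext_\beta q$ if and only if $\sigma'\Vdash Q(\Phi,b'\rest\var(p),\sigma,b)$. An atomic formula holds in $p$ if and only if $\sigma$ forces that it holds of $b$ in $\Phi[H]$. Now apply \ref{f:def}.
\end{proof}

From now on, types are handled through their names. If a type is known to exist with finitely many prescribed relations $\ext_\beta$ to given types, then a sufficiently strong oracle finds one by search. We always take the first name found.

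\subsection{The game}

The game $\G_\theta$ has two players, the \emph{extender} and the \emph{builder}. A play is a sequence
\[
   q_0,\quad p_1,\quad (v_1,q_1),\quad p_2,\quad (v_2,q_2),\quad\dots
\]
in which all the $p_m$ and $q_m$ are $(\theta+1)$-types, and $*\notin\var(q_m)$. The extender begins with any $q_0$. The rules are as follows.
\begin{itemize}
\item The builder plays $p_{m+1}$, with variables $\var(q_m)\cup\{*\}$, such that $q_m\ext_\theta p_{m+1}$.
\item The extender plays a number $v_{m+1}\notin\var(q_m)$ and a type $q_{m+1}$ such that $p_{m+1}[v_{m+1}]\ext_{\theta+1}q_{m+1}$.
\end{itemize}
Thus $q_m\ext_\theta q_{m+1}$. We denote a play by $\bar q$.

The \emph{passive} extender begins with the type of the empty assignment, and answers $p$ by $(v,p[v])$, where $v$ is the least unused number. Against the passive extender, $\var(q_m)=\{0,\dots,m-1\}$.

\begin{lemma}\label{lem:read}
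Suppose that $Z$ computes $\jump{\w}$ and an infinite play $\bar q$ against the passive extender. Suppose that $\B\cong\A$, and that some surjection $a\colon\Nat\to\B$ satisfies the same atomic formulas as $q_m$ on $\var(q_m)$, for every $m$. Then $Z\in\Spec(\A)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:names}(c), $Z$ computes the pull-back under $a$ of the atomic diagram of $\B$, including equality. Restricting it to the least element of each fibre of $a$ gives a copy of $\B$.
\end{proof}

The next proposition is where true stages are used. Its proof is given in Section~\ref{sec:pullback}. Note that it makes no assumption about the behaviour of $S'$.

\begin{proposition}\label{prop:pullback}
Let $\theta'=\theta+\gamma+1$, and suppose that $Z$ computes $\jump{\theta'+\w}$. Suppose that we are given an opening move $q_0$ of $\G_\theta$, an opening move $u_0$ of $\G_{\theta'}$ with the same variables and with $q_0\ext_\theta u_0$, and an index for a partial $Z^{(\gamma)}$-computable function $S'$.

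Uniformly in these data, there is a $Z$-computable strategy $S$ for the builder in $\G_\theta$, starting from $q_0$, which always has a legal reply. Every infinite play $\bar q$ that follows $S$ has a \emph{shadow}, a finite or infinite play $\bar q'$ of $\G_{\theta'}$, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\bar q'$ begins with $u_0$, and the builder follows $S'$ in it. It is infinite unless it reaches a position at which $S'$ does not supply a legal move.
\item If $q'_m$ is defined, then $q_m\ext_\theta q'_m$, and every variable of $q'_m$ occurs in $\bar q$.
\item $\bar q'$ is computed from $Z^{(\gamma)}$ and $\bar q$, uniformly.
\end{enumerate}
\end{proposition}

\subsection{If \texorpdfstring{$\alpha$}{alpha} is a successor}

This case follows the idea of \cite{ACKLMM}, and uses the proposition once. Let $\alpha=\beta+1$ with $\beta\ge\w$, and let $Z=\jump{\beta}$. By finite extensions, $Z'$ computes a real $X$ that meets or avoids every $Z$-c.e.\ set of strings. Then $X\nleT Z$, so $X\in\N_\alpha$, and $\B=\Psi[X]$ is a copy of $\A$ for some $\Psi$. By Lemma~\ref{lem:names} and \ref{f:truth}, $Z'$ can find a name for the $3$-type of any assignment into $\B$. It searches for a name, and an initial segment of $X$ forcing that name to be correct.

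So $Z'$ computes the following strategy $S'$ in $\G_2$. It keeps an assignment into $\B$, initially empty. When the extender plays $q$, it extends the assignment to $\var(q)$ so as to agree with $q$ at level $2$. It then sends $*$ to the least number not in the range, and plays the $3$-type of the result. After the extender's reply it renames $*$ accordingly. The required extension always exists, because $q$ agrees with the current assignment at level $3$.

Apply Proposition~\ref{prop:pullback} with $\theta=0$ and $\gamma=1$, taking $q_0$ and $u_0$ to be types of the empty assignment. Let $S$ play against the passive extender. The shadow is infinite. By (b), the union of the assignments kept by $S'$ satisfies the hypothesis of Lemma~\ref{lem:read}. Hence $Z\in\Spec(\A)$.

\subsection{If \texorpdfstring{$\alpha$}{alpha} has a ladder}

Let $\xi_k$, $\gamma_k$ and $\theta_k$ be as in Definition~\ref{def:ladder}, and let $Z_k=\jump{\xi_k}$. Uniformly in $k$, we have $Z_{k+1}\equiv_{\mathrm T}Z_k^{(\gamma_k)}$. By Lemma~\ref{lem:names}, $Z_k$ handles types, and the forcing of statements about them, up to level $\theta_{k+2}+1$.

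\subsubsection*{The generic copy}
Let $W_{i,j,k}$ be the set of strings $\tau$ such that the $i$th Turing functional, with oracle $Z_{k-1}$, halts on input $(j,k,\tau)$. Since $Z_k$ computes $Z_{k-1}'$, there are strings $\tau_0\prec\tau_1\prec\cdots$ of increasing length, with $\tau_k$ uniformly computable from $Z_k$, such that
\begin{equation}\label{eq:generic}
  \text{for $k\ge1$ and $i,j\le k$, the string $\tau_k$ meets or avoids $W_{i,j,k}$.}
\end{equation}
Let $X=\bigcup_k\tau_k$. A set of strings that is c.e.\ in some $Z_m$ equals $W_{i,0,k}$ for one $i$ and all $k>m$. So $X$ meets or avoids every such set. It follows that $X\in\N_\alpha$, and that \ref{f:truth} applies to $X$ for all limit $\xi\le\alpha$. Fix $\Psi$ such that $\B=\Psi[X]$ is a copy of $\A$.

\subsubsection*{The strategies}
For each $k$, and each assignment $a$ into $\Nat$, we define a partial strategy $S_k^a$ for the builder in $\G_{\theta_k}$. It is computable from $Z_k$, uniformly in $k$ and $a$. By the recursion theorem, the definition may use an index for the whole collection of strategies.

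Suppose that the extender opens with $q_0$. Call a pair $(a^+,z)$ a \emph{$\tau$-answer} to $(k,a,q_0)$ if:
\begin{itemize}
\item $a^+\supseteq a$ is an assignment with domain $\var(q_0)\cup\{*\}$, and $a^+(*)$ is the least number outside the range of $a$;
\item $z$ is a $(\theta_{k+1}+1)$-type with these variables, and $q_0\ext_{\theta_k}z$;
\item $\tau\Vdash\{G:a^+\text{ has type $z$ in }\Psi[G]\}$.
\end{itemize}
The strategy $S_k^a$ searches for a $\tau_k$-answer. If it finds one, it plays the $(\theta_k+1)$-type determined by $z$. The extender replies with $(v_1,q_1)$, where $z[v_1]\ext_{\theta_k+1}q_1$. By Lemma~\ref{lem:amalgam}, the strategy can find a $(\theta_{k+1}+1)$-type $u_0$, with variables $\var(q_1)$, such that
\[
   z[v_1]\ext_{\theta_{k+1}+1}u_0\qquad\text{and}\qquad q_1\ext_{\theta_k}u_0.
\]
From then on it follows the strategy given by Proposition~\ref{prop:pullback} for $Z_k$, $\theta_k$ and $\gamma_k$, with opening moves $q_1$ and $u_0$, and with
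\[
   S'=S_{k+1}^{a^+[v_1]}.
\]
If the initial search succeeds, then $S_k^a$ has a legal reply at every later turn, whatever $S'$ does.

\subsubsection*{The plays}
Given $j\ge1$, we attempt to define assignments $a_k$ and plays $\bar q^k$ of $\G_{\theta_k}$, for $k\ge j$. Let $a_j$ be empty, and let $\bar q^j$ be the play of $S_j^{a_j}$ against the passive extender. Suppose that $\bar q^k$ is an infinite play following $S_k^{a_k}$. With $a^+$ and $v_1$ as in that play, let $a_{k+1}=a^+[v_1]$. Let $\bar q^{k+1}$ be the shadow of the part of $\bar q^k$ that begins with $q^k_1$. It follows $S_{k+1}^{a_{k+1}}$.

By Proposition~\ref{prop:pullback}(c), these instructions compute $\bar q^k$ from $Z_k$, uniformly in $j$ and $k$, as far as they succeed. The pair $(a_k,q^k_0)$ is obtained already from $Z_{k-1}$. For $k=j$ this is clear, and for $k>j$ it is found in the first moves of $\bar q^{k-1}$.

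Let $U_{j,k}$ be the set of strings $\tau$ such that this computation of $(a_k,q_0^k)$ halts and there is a $\tau$-answer to $(k,a_k,q^k_0)$. This set is closed under extension. Since $\theta_{k+1}+\w\le\xi_{k-1}$, it is c.e.\ in $Z_{k-1}$, uniformly in $j$ and $k$. So there is one index $i$ such that $U_{j,k}=W_{i,j,k}$ whenever $1\le j\le k$. \emph{Fix $j\ge\max\{i,1\}$.} By \eqref{eq:generic}, $\tau_k$ meets or avoids $U_{j,k}$ for all $k\ge j$.

\begin{lemma}\label{lem:tower}
For all $k\ge j$, the play $\bar q^k$ is infinite, and $a_{k+1}\rest\var(q_0^k)$ satisfies the same atomic formulas in $\B$ as $q_0^k$.
\end{lemma}

\begin{proof}
We prove this by induction, together with the following statement.
\begin{itemize}
\item[$(\dagger_k)$] The pair $(a_k,q_0^k)$ is defined, and the $(\theta_k+1)$-type $y$ of $a_k$ in $\B$ satisfies $y\ext_{\theta_k+1}q_0^k$.
\end{itemize}
For $k=j$ it holds because $a_j$ is empty.

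Assume $(\dagger_k)$, and the lemma for smaller indices. By $(\dagger_k)$, we can extend $a_k$ in $\B$ to an assignment on $\var(q_0^k)$ that agrees with $q^k_0$ at level $\theta_k$. Send $*$ to the least number outside the range of $a_k$, and take a name for the $(\theta_{k+1}+1)$-type of the result. By \ref{f:truth}, this is a $\tau$-answer for all sufficiently long $\tau\prec X$. Therefore $\tau_k$ does not avoid $U_{j,k}$. So it meets this set, and hence belongs to it.

Thus $S_k^{a_k}$ finds a $\tau_k$-answer $(a^+,z)$, and replies legally at every turn. Hence $\bar q^k$ is infinite; for $k>j$ this uses Proposition~\ref{prop:pullback}(a). Since $\tau_k\prec X$, by \ref{f:truth} the assignment $a^+$ does have type $z$ in $\B$. As $q_0^k\ext_{\theta_k}z$, the statement about atomic formulas follows. Finally, $a_{k+1}$ has type $z[v_1]$, and $z[v_1]\ext_{\theta_{k+1}+1}u_0=q_0^{k+1}$. This is $(\dagger_{k+1})$.
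\end{proof}

Let $a=\bigcup_{k\ge j}a_k$. It is onto $\B$, since the range of $a_{k+1}$ contains the least number missed by $a_k$. By Proposition~\ref{prop:pullback}(b), we have $q^k_{m+1}\ext_0q^{k+1}_m$ for all $k\ge j$ and all $m$. Applying this $m$ times gives
\[
    q^j_m\ext_0q^{j+m}_0 .
\]
So by Lemma~\ref{lem:tower}, $a$ is defined on $\var(q^j_m)=\{0,\dots,m-1\}$, and satisfies the same atomic formulas there as $q^j_m$. The play $\bar q^j$ is $Z_j$-computable. By Lemma~\ref{lem:read}, $Z_j=\jump{\xi_j}$ computes a copy of $\A$. This proves Theorem~\ref{thm:copy}, given Proposition~\ref{prop:pullback}.

\section{Pulling back a strategy}\label{sec:pullback}

It remains to prove Proposition~\ref{prop:pullback}. We use the relations $\preceq_\beta$, for $\beta\le\gamma$, and the guesses $g_t$ associated with $Z$. We write $\kappa=\theta'+1$. By Lemma~\ref{lem:names}, $Z$ handles types up to level $\kappa$. In particular, it can recognise legal moves of $\G_{\theta'}$.

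Stage $t$ ends when the extender has played $q_t$. At that point we will have a $\kappa$-type $u_t$, and a finite play $\pi_t$ of $\G_{\theta'}$ that ends with a move of the extender. Let $e_t$ be the type played in that move. We maintain:
\begin{enumerate}[label=\textup{(I\arabic*)},leftmargin=4em]
\item\label{i:cover} $\var(u_t)=\var(q_t)$ and $q_t\ext_\theta u_t$;
\item\label{i:levels} if $r\preceq_\beta t$, then $u_r\ext_{\theta+\beta}u_t$;
\item\label{i:play} $e_t\ext_\kappa u_t$.
\end{enumerate}
At stage $0$ we take the given $u_0$, and let $\pi_0$ consist of the single move $u_0$.

\subsection{Returning to an earlier stage}

Let $t>0$, and suppose that the conditions hold at all earlier stages. Let $s$ be the greatest stage below $t$ with $s\preceq_\gamma t$.

\begin{lemma}\label{lem:fallback}
There is a $\kappa$-type $w$, with variables $\var(u_{t-1})$, such that $u_s\ext_\kappa w$, and such that $u_r\ext_{\theta+\beta}w$ whenever $r<t$ and $r\preceq_\beta t$.
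\end{lemma}

\begin{proof}
For $r<t$, let $\beta(r)$ be the greatest $\beta\le\gamma$ with $r\preceq_\beta t$. Let $r_0=t-1$. Given $r_i$, put $\beta_i=\beta(r_i)$. If $\beta_i<\gamma$, let $r_{i+1}$ be the greatest $r<t$ with $\beta(r)>\beta_i$; there is one, as $\beta(0)=\gamma$. The stages $r_i$ decrease and the ordinals $\beta_i$ increase, and the sequence ends with $r_m=s$.

For $i<m$, \ref{ts:nested} and \ref{ts:tree} give $r_{i+1}\preceq_{\beta_i}r_i\preceq_{\beta_i}t$. Since $r_{i+1}\preceq_{\beta_i+1}t$, \ref{ts:club} gives $r_{i+1}\preceq_{\beta_i+1}r_i$. By \ref{i:levels},
\[
   u_{r_{i+1}}\ext_{\theta+\beta_i+1}u_{r_i}.
\]
Let $w_0=u_{t-1}$. Given $w_i$ with $u_{r_i}\ext_\kappa w_i$, we have $u_{r_{i+1}}\ext_{\theta+\beta_i+1}w_i$. So Lemma~\ref{lem:amalgam} gives a $\kappa$-type $w_{i+1}$, with the same variables as $w_i$, such that
\[
   u_{r_{i+1}}\ext_\kappa w_{i+1}\qquad\text{and}\qquad w_i\ext_{\theta+\beta_i}w_{i+1}.
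\]
Let $w=w_m$. Then $u_s\ext_\kappa w$. Since the $\beta_i$ increase, $u_{r_i}\ext_{\theta+\beta_i}w$ for all $i\le m$.

Now suppose that $r<t$ and $r\preceq_\beta t$. Let $i$ be least with $\beta\le\beta_i$. Then $r\le r_i$, so $r\preceq_\beta r_i$ by \ref{ts:tree}. Hence $u_r\ext_{\theta+\beta}u_{r_i}\ext_{\theta+\beta}w$.
\end{proof}

By \ref{ts:max}, the requirements on $w$ amount to finitely many relations that $Z$ can list and decide. So $Z$ can find such a type.

\subsection{The move at stage \texorpdfstring{$t$}{t}}

Find $w$ as in Lemma~\ref{lem:fallback}. By \ref{i:play}, $e_s\ext_\kappa w$. Run $S'$ on the position $\pi_s$ for $t$ steps, with oracle $g_t$. We choose a $\kappa$-type $w^*$, with variables $\var(w)\cup\{*\}$, according to the outcome.

\emph{Case 1: the computation returns a legal move $p'$.} Then $\var(p')\cap\var(w)=\var(e_s)$, and both $p'$ and $w$ agree with $e_s$ at level $\theta'=\theta+\gamma+1$. By Lemma~\ref{lem:amalgam}, we can choose $w^*$ with
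\[
    p'\ext_\kappa w^*\qquad\text{and}\qquad w\ext_{\theta+\gamma}w^*.
\]

\emph{Case 2: otherwise.} Choose any $w^*$ with $w\ext_\kappa w^*$.

The strategy $S$ plays the $(\theta+1)$-type determined by $w^*$. This is legal: since $t-1\preceq_0t$, we have $q_{t-1}\ext_\theta u_{t-1}\ext_\theta w\ext_\theta w^*$.

The extender answers with $(v_t,q_t)$, where $w^*[v_t]\ext_{\theta+1}q_t$. By Lemma~\ref{lem:amalgam}, we find a $\kappa$-type $u_t$, with variables $\var(q_t)$, such that
\[
    w^*[v_t]\ext_\kappa u_t\qquad\text{and}\qquad q_t\ext_\theta u_t.
\]
This gives \ref{i:cover}. In both cases $w\ext_{\theta+\gamma}u_t$, so \ref{i:levels} follows from the choice of $w$.

In Case~1, let $\pi_t$ be $\pi_s$ followed by the moves $p'$ and $(v_t,u_t)$. The second of these is legal, because $v_t\notin\var(e_s)$ and $p'[v_t]\ext_\kappa u_t$. Here $e_t=u_t$, so \ref{i:play} holds. In Case~2, let $\pi_t=\pi_s$. Then $e_t=e_s\ext_\kappa w\ext_\kappa u_t$, and again \ref{i:play} holds.

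All the searches terminate, whether or not the guess $g_t$ is correct. So $S$ is a $Z$-computable strategy that always has a legal reply.

\subsection{The shadow}

Let $\bar q$ be an infinite play following $S$, and let $0=t_0<t_1<\cdots$ be the true stages. By \ref{ts:true}, at stage $t=t_{n+1}$ we have $s=t_n$. So $\pi_{t_{n+1}}$ extends $\pi_{t_n}$, by at most one move of each player. Let $\bar q'=\bigcup_n\pi_{t_n}$. This is computable from $Z^{(\gamma)}$ and $\bar q$, which gives (c).

At a true stage, $g_t\prec Z^{(\gamma)}$. So every move of the builder in $\bar q'$ is the one supplied by $S'$. If $S'$ supplies a legal move at a position $\pi_{t_n}$, then its computation is seen at all sufficiently late true stages. Hence $\bar q'$ continues beyond that position. This gives (a).

Finally, if $q'_m$ is defined, then $q'_m=u_t$ for a true stage $t\ge m$. By \ref{i:cover}, it has the same variables as $q_t$, and $q_m\ext_\theta q_t\ext_\theta q'_m$. This gives (b). The proof of Proposition~\ref{prop:pullback} is complete, and with it the proofs of Theorems~\ref{thm:copy} and~\ref{thm:classification}. \qed

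\begin{thebibliography}{GHK{\etalchar{+}}05}
\providecommand{\etalchar}[1]{$^{#1}$}

\bibitem[ACK+16]{ACKLMM}
U.~Andrews, M.~Cai, I.~Sh. Kalimullin, S.~Lempp, J.~S. Miller and A.~Montalb\'an, \emph{The complements of lower cones of degrees and the degree spectra of structures}, J. Symb. Log. 81 (2016), 997--1006.

\bibitem[AK18]{AndrewsKnight}
U.~Andrews and J.~F. Knight, \emph{Strongly minimal theories with recursive models}, J. Eur. Math. Soc. 20 (2018), 1561--1594.

\bibitem[Ash86]{Ash}
C.~J. Ash, \emph{Recursive labelling systems and stability of recursive structures in hyperarithmetical degrees}, Trans. Amer. Math. Soc. 298 (1986), 497--514.

\bibitem[AK00]{AK}
C.~J. Ash and J.~F. Knight, \emph{Computable structures and the hyperarithmetical hierarchy}, North-Holland, 2000.

\bibitem[CFI92]{CFI}
J.-Y. Cai, M.~F\"urer and N.~Immerman, \emph{An optimal lower bound on the number of variables for graph identification}, Combinatorica 12 (1992), 389--410.

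\bibitem[CGH]{CGH}
R.~Chen, D.~Gonzalez and M.~Harrison-Trainor, \emph{Optimal syntactic definitions of back-and-forth types}, preprint.

\bibitem[DGHT22]{DGHT}
A.~Day, N.~Greenberg, M.~Harrison-Trainor and D.~Turetsky, \emph{An effective classification of Borel Wadge classes}, arXiv preprint, November 2022.

\bibitem[GHK+05]{GHKMMS}
S.~Goncharov, V.~Harizanov, J.~Knight, C.~McCoy, R.~Miller and R.~Solomon, \emph{Enumerations in computable structure theory}, Ann. Pure Appl. Logic 136 (2005), 219--246.

\bibitem[GMS13]{GMS}
N.~Greenberg, A.~Montalb\'an and T.~A. Slaman, \emph{Relative to any non-hyperarithmetic set}, J. Math. Log. 13 (2013), 1250007.

\bibitem[HKSS02]{HKSS}
D.~R. Hirschfeldt, B.~Khoussainov, R.~A. Shore and A.~M. Slinko, \emph{Degree spectra and computable dimensions in algebraic structures}, Ann. Pure Appl. Logic 115 (2002), 71--113.

\bibitem[Kal08]{Kalimullin}
I.~Sh. Kalimullin, \emph{Almost computably enumerable families of sets}, Sb. Math. 199 (2008), 1451--1458.

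\bibitem[Kec73]{Kechris}
A.~S. Kechris, \emph{Measure and category in effective descriptive set theory}, Ann. Math. Logic 5 (1973), 337--384.

\bibitem[Kni86]{Knight:jumps}
J.~F. Knight, \emph{Degrees coded in jumps of orderings}, J. Symb. Log. 51 (1986), 1034--1042.

\bibitem[Kni90]{Knight:workers}
J.~F. Knight, \emph{Constructions by transfinitely many workers}, Ann. Pure Appl. Logic 48 (1990), 237--259.

\bibitem[Mon14]{Montalban:true}
A.~Montalb\'an, \emph{Priority arguments via true stages}, J. Symb. Log. 79 (2014), 1315--1335.

\bibitem[Mon]{Montalban:game}
A.~Montalb\'an, \emph{A new game metatheorem for Ash--Knight style priority constructions}, preprint.

\bibitem[Sac90]{Sacks}
G.~E. Sacks, \emph{Higher recursion theory}, Springer, 1990.

\bibitem[Sla98]{Slaman}
T.~A. Slaman, \emph{Relative to any nonrecursive set}, Proc. Amer. Math. Soc. 126 (1998), 2117--2122.

\bibitem[Weh98]{Wehner}
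S.~Wehner, \emph{Enumerations, countable structures and Turing degrees}, Proc. Amer. Math. Soc. 126 (1998), 2131--2139.

\end{thebibliography}

\end{document}
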